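\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Kum}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bT}{\overline{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Threefolds of prescribed Selmer rank]{Infinitely many threefolds of any prescribed Selmer rank\\ with surjective $p$-adic Abel--Jacobi map}
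\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bloch and Kato conjectured that the Selmer group of the odd cohomology
of a variety over a number field is spanned by algebraic cycles. We
prove instances of this conjecture in codimension $2$ and in every
positive rank. Given $r\geq1$, a prime $p\geq11$ not dividing $r$, and
a number field containing the $pr$-th roots of unity, we find
infinitely many threefolds with $h^{3,0}\neq0$ whose third cohomology
is absolutely irreducible over $\Q_p(\zeta_p)$ and has Selmer group of
dimension exactly $r$, spanned by explicit curves. These curves are
independent modulo algebraic equivalence. The upper bound is a
$(\zeta_p-1)$-descent at parameters supplied by Kai's theorem on
linear patterns of prime elements.
\end{abstract}
\maketitle

\section{Introduction}

For a smooth projective variety $X$ over a number field $K$, the
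homologically trivial cycles of codimension $c$ admit a $p$-adic
Abel--Jacobi map
\[
\AJ:\CH^c(X)_0\otimes\Q_p\longrightarrow
H^1\bigl(K,H^{2c-1}(X_{\overline K},\Q_p(c))\bigr).
\]
Bloch and Kato \cite[Conjecture~5.3]{BK} predict that its image is the
Selmer group $H^1_f$. For $c=1$ this amounts to the finiteness of the
$p$-primary Tate--Shafarevich group of the Picard variety. The first
case that goes beyond abelian varieties is that of curves on a
threefold with $h^{3,0}\neq0$.

Most of the evidence in this case concerns ranks $0$ and $1$. Bloch
\cite{Blo} and Buhler--Schoen--Top \cite{BST} studied cycles on triple
products of elliptic curves. Nekov\'a\v r \cite{Nek} proved that a
Heegner cycle with nonzero class controls the corresponding Selmer
group, and further rank-$1$ theorems of this kind appear in
\cite{CH,LTXZZ}. They rely on Euler systems, and hence on automorphic
forms. There are also many lower bounds for groups of cycles modulo
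algebraic equivalence, from Griffiths \cite{Gri} and Clemens \cite{Cle}
to the 2026 work of Shnidman and Sweeting \cite{SS}, but these do not
bound a Selmer group from above.

Our main theorem proves the surjectivity of $\AJ$ for infinitely many
threefolds in each positive rank. We know of no earlier infinite
family of irreducible representations, not arising from abelian
varieties, for which it has been proved in a rank greater than $1$.
Irreducibility matters here, since it prevents the rank from being
assembled out of summands of rank $1$.

\begin{thm}\label{thm-main}
Let $r\geq1$, let $p\geq11$ be a prime not dividing $r$, and let $K$ be
a number field containing the $pr$-th roots of unity. Put
$E=\Q_p(\zeta_p)$. There are infinitely many smooth projective
threefolds $X/K$, with pairwise nonisomorphic Galois representations
$V=H^3(X_{\overline K},\Q_p(2))$, such that:
\begin{enumerate}[label=(\roman*)]
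\item $V$ is an absolutely irreducible $E$-linear representation of
$G_K$, and $h^{3,0}(X)\neq0$;
\item $\dim_E H^1_f(K,V)=r$, and $\AJ$ maps $\CH^2(X)_0\otimes\Q_p$
onto $H^1_f(K,V)$;
\item $\AJ$ vanishes on cycles that are algebraically trivial over
$\overline K$.
\end{enumerate}

More precisely, there are polynomials
\[
f(x)=x^a(x^r-1)(x^r-z^r),\qquad g(x)=x^b(x-z'')^b
\]
over $K$, with $r\mid a$, and an element $z'\in K^\times$ such that,
for infinitely many $t\in K$, one may take for $X$ a smooth projective
model of
\begin{equation}\label{eq-threefold}
w^p=\frac{f(x_1)\,g(t-x_1-x_2)}{f(z'/x_2)\,g(y)}.
\end{equation}
\end{thm}

For example, rank $2$ occurs over $\Q(\zeta_{11})$. In general the
field depends on $r$. The theorem concerns the single prime $p$, and
makes no assertion about the kernel of $\AJ$ or about $L$-functions.

The cycles are visible in the equation. For each $\omega\in\mu_r$, the
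right side of \eqref{eq-threefold} is identically $1$ along the conic
\[
x_1x_2=\omega z',\qquad y=t-x_1-x_2,
\]
so this conic lifts to $X$. The main task is to show that the Selmer
group contains nothing beyond the span of these $r$ lifts.

For this we combine descent with Kai's theorem on prime values of
linear forms \cite{Kai}. That combination is due to Koymans and Pagano
\cite{KP24}. It has produced elliptic curves of exact rank $1$
\cite{KP25} and of exact ranks up to $4$ \cite{Zyw} over every number
field, as well as Jacobians of rank $1$ \cite{KM}. As in \cite{ABHS}
and in Savoie's construction of ranks $4$ and $6$ over $\Q(i)$
\cite{Sav}, we descend through the ramified prime of a cyclotomic
ring. We shrink the Selmer group by adding one place at a time,
following Colliot-Th\'el\`ene, Skorobogatov and Swinnerton-Dyer
\cite{CSS}. An auxiliary place at which all $S$-units become $p$-th
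powers is modeled on \cite[Lemma~5.8]{Zyw}.

In our setting there is no isogeny and there are no homogeneous spaces
to test for local points. We work instead with a lattice on which the
fundamental group acts trivially modulo $\lambda=\zeta_p-1$. Its
reduction modulo $\lambda^2$ determines the local conditions at the new
bad primes. The resulting descent bounds the Selmer rank of a suitable
fiber by a count of Galois invariants, modulo $\lambda^2$, in the
cohomology of the whole family. The family \eqref{eq-threefold} is an
additive convolution, so this cohomology is a tensor product, and the
count can be made by hand.

The paper is organized as follows. Section~\ref{sec-descent} proves the
descent bound for a general class of local systems.
Section~\ref{sec-conv} shows that this class is stable under
convolution. In Section~\ref{sec-threefolds} we construct the
threefolds and their cycles and prove Theorem~\ref{thm-main}.

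\section{Descent and prime specializations}\label{sec-descent}

\subsection{Lattices and parabolic cohomology}

Let $p$ be an odd prime and let $K$ be a number field containing a
primitive $p$-th root of unity $\zeta$. Set
\[
\OO=\Z_p[\zeta],\qquad E=\Q_p(\zeta),\qquad \lambda=\zeta-1.
\]
We identify $\mu_p$ with $\F_p$ by means of $\zeta$. For a field
$F\supseteq K$ we write $H^1(F,\F_p)=F^\times/p$ additively, and
$(\cdot,\cdot)_v$ denotes the $\F_p$-valued Hilbert symbol. Since $K$
is totally complex, we consider only finite places. An embedding
$\overline K\subset\C$ is fixed.

A \emph{lattice of weight $h$} on a connected $K$-variety is a lisse
sheaf $T$ of finite free $\OO$-modules with two properties. First, the
arithmetic fundamental group acts trivially on $\bT=T/\lambda T$.
Second, there is a perfect equivariant pairing
$\langle\cdot,\cdot\rangle:T\times T\to\OO(-h)$, sesquilinear for
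$\zeta\mapsto\zeta^{-1}$. We write $V=T\otimes_\OO E$. The rank-$1$
Kummer sheaf $\Kum(f)$ attached to $\sqrt[p]{f}$, for an invertible
function $f$, is a lattice of weight $0$.

For $\sigma$ in the fundamental group, put
\[
\eps(\sigma)=\frac{\sigma-1}{\lambda}\bmod\lambda\ \in\End(\bT).
\]
Then $\eps$ is a homomorphism. Modulo $\lambda^2$, the cyclotomic
character is trivial and the conjugate of $\lambda$ is $-\lambda$.
Hence,
\begin{equation}\label{eq-selfadjoint}
\langle\eps(\sigma)x,y\rangle=\langle x,\eps(\sigma)y\rangle
\qquad\text{for }x,y\in\bT.
\end{equation}

Now let $U=\A^1\setminus\{b_1,\dots,b_k\}$ with $b_j\in K$. Choose
standard loops $\gamma_j$ around the $b_j$, and let
$\gamma_\infty=\gamma_1\cdots\gamma_k$. We call a nonzero lattice $T$
on $U$ \emph{nonresonant} if each of $\gamma_1,\dots,\gamma_k$ is
semisimple with eigenvalues in $\mu_p$, and every eigenvalue of
$\gamma_\infty$ is a primitive $p$-th root of unity. We call it
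\emph{admissible} if moreover each $\gamma_j-1$ has rank $1$.

For nonresonant $T$, set $\gamma_0=\gamma_\infty^{-1}$ and
\[
N_j=\eps(\gamma_j),\qquad T_j=T\cap(\gamma_j-1)V
\qquad(0\leq j\leq k).
\]
The nonzero eigenvalues of $(\gamma_j-1)/\lambda$ are units. Therefore
\[
T=T^{\gamma_j}\oplus T_j,\qquad (\gamma_j-1)T=\lambda T_j,\qquad
\bT=\ker N_j\oplus\im N_j,
\]
and $T_j$ reduces to $\im N_j$. The last decomposition is orthogonal by
\eqref{eq-selfadjoint}, so the pairing is nondegenerate on $\im N_j$.
Also, $N_0=-(N_1+\dots+N_k)$ is invertible.

Evaluating cocycles on $\gamma_1,\dots,\gamma_k$ gives
\[
H:=H^1(U_{\overline K},T)=T^k/B,\qquad
B=\{((\gamma_j-1)x)_j:x\in T\}.
\]
Let $H_{\mathrm{par}}=(T_1\oplus\dots\oplus T_k)/B$. It consists of the
classes whose restriction to each $\langle\gamma_j\rangle$ is torsion,
so it is $G_K$-stable. Note that $H/H_{\mathrm{par}}$ is torsion-free.
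Define $W(T)=H_{\mathrm{par}}/\text{torsion}$.

\begin{lem}\label{lem-parabolic}
Let $T$ be a nonresonant lattice of weight $h$.
\begin{enumerate}[label=(\roman*)]
\item $G_K$ acts trivially on $H/\lambda H$. The kernel of
$H_{\mathrm{par}}/\lambda\to\overline{W(T)}$ has dimension
$\operatorname{rk}T$, and
\begin{equation}\label{eq-Wbar}
\overline{W(T)}\cong
\Bigl\{(m_j)\in\bigoplus_{j=1}^k\im N_j:\sum_j m_j=0\Bigr\}.
\end{equation}
\item $W(T)$ is a lattice of weight $h+1$ on $\operatorname{Spec}K$,
and $W(T)\otimes E=H^1_c(\A^1_{\overline K},\iota_*V)$, where
$\iota:U\to\A^1$ is the inclusion.
\end{enumerate}
The same holds over a smooth base when the $b_j$ are disjoint sections.
\end{lem}

\begin{proof}
An affine curve has no geometric $H^2$, so
$H/\lambda^i=H^1(U_{\overline K},T/\lambda^i)$. For $i=1$ this is
$H^1(U_{\overline K},\F_p)\otimes\bT$, and the Kummer classes of the
functions $t-b_j$ form an invariant basis of the first factor. The map
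$x\mapsto(N_jx)_{j\geq1}$, followed by summation, is the isomorphism
$-N_0$. Thus $\lambda^{-1}B$ is saturated, the torsion of
$H_{\mathrm{par}}$ is $\lambda^{-1}B/B$, and the reduction of
$\lambda^{-1}B$ is complementary to the right side of \eqref{eq-Wbar}.
This proves (i).

The image of $H^1_c(U_{\overline K},T)$ in $H$ consists of the classes
that vanish on every $\langle\gamma_j\rangle$, including $j=0$. These
are the cocycles whose value at $\gamma_j$ lies in $\lambda T_j$, and
the condition for $j=0$ follows from the others. So the image is
$\lambda H_{\mathrm{par}}$. Since $W(T)$ is saturated in
$H/\text{torsion}$, Poincar\'e duality pairs $\lambda W(T)$ perfectly
with $W(T)$. Rescaling by $\lambda$ gives the required pairing.
Finally, the image of $H^1_c$ in $H^1$ with coefficients in $V$ is the
cohomology of the middle extension of $V$ to $\PP^1$, whose stalk at
$\infty$ is zero. All these constructions commute with base change in
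families.
\end{proof}

Let $d(T)$ be the dimension of the subspace of $\overline{W(T)}$ killed
by $\eps(\sigma)$ for all $\sigma\in G_K$. It depends only on the
Galois module $W(T)/\lambda^2$. The rest of this section proves the
following result.

\begin{thm}\label{thm-descent}
Let $T$ be an admissible lattice of weight $-1$ on $U$. Assume:
\begin{enumerate}[label=(\alph*)]
\item $T$ extends to a lisse sheaf on a model of $U$ over a ring of
$S$-integers;
\item for every $v\mid p$ and $t\in U(K_v)$, the representation $V_t$
is de Rham, with Hodge--Tate weights bounded independently of $t$;
\item for every $v$ and $t\in U(K_v)$, the Weil--Deligne representation
of $V_t$ is pure of weight $-1$, in the sense of the monodromy-weight
conjecture.
\end{enumerate}
Then, given a finite set of places $S_0$, there is $t\in U(K)$ such
that:
\begin{enumerate}[label=(\roman*)]
\item $\dim_EH^1_f(K,V_t)\leq d(T)$;
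\item every class in the kernel of $H^1(U,V)\to H^1(K,V_t)$ vanishes in
$H^1(U_{\overline K},V)$;
\item for each $0\leq j\leq k$, some element $\sigma$ of an inertia
group at a place outside $S_0$ acts on $T_t$ with $\eps(\sigma)=N_j$.
\end{enumerate}
\end{thm}

\subsection{The local descent conditions}

Assume the hypotheses of Theorem~\ref{thm-descent}. By (c), Frobenius
does not have eigenvalue $1$ on the kernel of the monodromy operator.
As $V_t^\vee(1)\cong V_t$ over $\Q_p$, local duality and
\cite[Section~3]{BK} give
\begin{equation}\label{eq-purity}
H^1(K_v,V_t)=0\quad(v\nmid p),\qquad
H^1_f(K_v,V_t)=H^1_g(K_v,V_t)\quad(v\mid p).
\end{equation}
Over $K$ or $K_v$, let $H^1_f(\cdot,T_t)$ be the inverse image of
$H^1_f(\cdot,V_t)$. Let $\Lambda_v(t)$ be the image of
$H^1_f(K_v,T_t)$ in $H^1(K_v,\bT)=K_v^\times/p\otimes\bT$. The Hilbert
symbol and the pairing on $\bT$ define a bilinear form
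$\langle\cdot,\cdot\rangle_v$ on this space. It vanishes on
$\Lambda_v(t)\times\Lambda_v(t)$ by \cite[Proposition~3.8]{BK}.

\begin{lem}\label{lem-continuity}
For $t\in U(K_v)$ and all $t'$ sufficiently close to $t$, we have
$\Lambda_v(t')\subseteq\Lambda_v(t)$.
\end{lem}

\begin{proof}
Since $H^1(K_v,\bT)$ is finite, it is enough to show that a class $c$
lying in $\Lambda_v(t_i)$ for a sequence $t_i\to t$ lies in
$\Lambda_v(t)$. Apply Krasner's lemma to the covers trivializing the
sheaves $T/\lambda^m$. After conjugation by elements of the monodromy
group, which act trivially on $\bT$, the representations $T_{t_i}$
converge uniformly to $T_t$. Choose cocycles for $T_{t_i}$ that lie in
$H^1_f$ and lift $c$. As $G_{K_v}$ is topologically finitely generated,
a subsequence converges uniformly to a cocycle for $T_t$ lifting $c$.

If $v\nmid p$, we are done by \eqref{eq-purity}. If $v\mid p$, we use
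the theorem of Berger and Colmez that being de Rham with Hodge--Tate
weights in a fixed interval is a closed condition in a family of
representations \cite[Th\'eor\`eme~B]{BC}. Applied over the Banach
algebra of convergent sequences, it shows that the limiting extension
is de Rham. Its class therefore lies in $H^1_g=H^1_f$.
\end{proof}

Choose a new coordinate $s=\alpha/\beta$ on $\PP^1$ in which
$\infty,b_1,\dots,b_k$ become finite points $s_0,s_1,\dots,s_k\in K$.
Put $\ell_j=\alpha-s_j\beta$. For a finite set $S$ of places, let
\[
\widetilde G_S=\bigl(\OO_{K,S}^\times\times
\ell_0^{\Z}\times\dots\times\ell_k^{\Z}\bigr)/p,
\]
and let $G_S$ be the subgroup of elements of total degree $0$ modulo
$p$. Then $G_S$ is a subgroup of $H^1(U,\F_p)$, the group of invertible
functions on $U$ modulo $p$-th powers.

For $c\in H^1(U,\bT)$, let $m_j(c)\in\bT$ be its order at $s_j$. The
class $\eps\in H^1(U,\End\bT)$ has order $N_j$ at $s_j$, and
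$\eps\cup c\in H^2(U,\bT)$ is the obstruction to lifting $c$ to
$T/\lambda^2$. Its residue at $s_j$ is
\begin{equation}\label{eq-residue}
\rho_j(c)=N_jc_j-\eps_jm_j(c)\ \in K^\times/p\otimes\bT,
\end{equation}
where $c_j$ and $\eps_j$ are the leading coefficients of $c$ and $\eps$
with respect to $s-s_j$. For $\xi\in\bT$ with lift $\tilde\xi\in T$,
the class $\eps\xi$ is the reduction of the cocycle
$\sigma\mapsto(\sigma-1)\tilde\xi/\lambda$. Hence
$\eps\cup\eps\xi=0$. Subtracting such a class from $c$ shows that
$\rho_j(c)\in K^\times/p\otimes\im N_j$ whenever $m_j(c)\in\im N_j$.

Enlarge $S_0$ so that it contains the places above $p$, the ring
$\OO_{K,S_0}$ is principal, the $s_j$ are $S_0$-integers with
invertible differences, $T$ is lisse on
$\PP^1_{\OO_{K,S_0}}\setminus\{s_0,\dots,s_k\}$, and
$\eps\in G_{S_0}\otimes\End\bT$.

For $v\notin S_0$, we say that $t\in U(K_v)$ has \emph{type $j$} if
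$v(s(t)-s_j)=1$. For such a point, define
\[
\Lambda_v^j(t)=\{c\in K_v^\times/p\otimes\bT:
v(c)\in\im N_j,\ \eps(t)\cup c=0\}.
\]
Here $H^2(K_v,\bT)$ is identified with $\bT$ by the Hilbert symbol.

\begin{lem}\label{lem-local}
Suppose that $t\in U(K_v)$ has type $j$.
\begin{enumerate}[label=(\roman*)]
\item $\Lambda_v(t)\subseteq\Lambda_v^j(t)$.
\item Let $c'\in\Lambda^j_v(t)$, and write $v(c')=N_j\xi$ with
$\xi\in\im N_j$. If $v(c)\in\im N_j$, then
\[
\langle c,c'\rangle_v=-\langle\eps(t)\cup c,\xi\rangle.
\]
In particular, $\Lambda_v^j(t)$ is isotropic.
\item If $S\supseteq S_0$, $v\notin S$, and $c\in G_S\otimes\bT$, then
$\eps(t)\cup c(t)=(s(t)-s_j,\rho_j(c))_v$.
\end{enumerate}
\end{lem}

\begin{proof}
A class in $\Lambda_v(t)$ lifts to $T_t/\lambda^2$, so its product with
$\eps(t)$ is zero. By \eqref{eq-purity}, it is the reduction of a
cocycle $\sigma\mapsto(\sigma-1)x$ with $x\in V_t$. By Abhyankar's
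lemma, inertia acts through a conjugate of the closed subgroup
generated by $\gamma_j$. The values of the cocycle on inertia thus lie
in a conjugate of $T_j$, which reduces to $\im N_j$. This proves (i).

In (ii), the class $c'-\eps(t)\xi$ is unramified. Write it as
$u\otimes x$, where $u$ is a unit that is not a $p$-th power. Its
product with $\eps(t)$ vanishes, so $N_jx=0$. Then $x$ is orthogonal to
$v(c)$, and $\langle c,u\otimes x\rangle_v=0$. The formula now follows
from \eqref{eq-selfadjoint} and the skew-symmetry of the Hilbert
symbol. Part (iii) is the formula for the tame symbol.
\end{proof}

\subsection{Simultaneous prime values}

We use Kai's theorem in the following form
\cite[Proposition~13.2]{Kai}. \emph{Let $S\supseteq S_0$ be finite, and
let $(\alpha_v,\beta_v)\in K_v^2$ be given for $v\in S$. Then there is
$(\alpha,\beta)\in\OO_{K,S}^2$, arbitrarily close to each
$(\alpha_v,\beta_v)$, such that the $\ell_j(\alpha,\beta)$ are pairwise
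nonassociate prime elements of $\OO_{K,S}$.}

By Dirichlet's theorem for ray classes, there is a principal prime
$v_0=(q)$ outside $S_0$ such that $q$ is a $p$-th power at every place
of $S_0$. Fix a unit $u$ of $K_{v_0}$ that is not a $p$-th power. A
\emph{local datum} consists of a finite set $S\supseteq S_0\cup\{v_0\}$
and pairs $(\alpha_v,\beta_v)$ for $v\in S$, defining points
$t_v\in U(K_v)$, such that:
\begin{itemize}
\item $(\alpha_{v_0},\beta_{v_0})=((s_0+q)u,u)$;
\item $q$ is a $p$-th power at every $v\in S\setminus\{v_0\}$;
\item for $v\in S\setminus S_0$, the point $t_v$ has some type $j(v)$.
\end{itemize}
Such a datum exists with $S=S_0\cup\{v_0\}$. Write $\Lambda_v$ for
$\Lambda_v(t_v)$ if $v\in S_0$, and for $\Lambda_v^{j(v)}(t_v)$
otherwise. Define
\[
\varphi_j:\OO_{K,S}^\times/p\longrightarrow\F_p,\qquad
\varphi_j(x)=\sum_{v\in S}(\ell_j(\alpha_v,\beta_v),x)_v.
\]
The \emph{formal Selmer group} $\cS$ of the datum is the finite group
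of all $c\in G_S\otimes\bT$ satisfying
\[
m_j(c)\in\im N_j,\quad \varphi_j(\rho_j(c))=0\quad(0\leq j\leq k),
\qquad c(t_v)\in\Lambda_v\quad(v\in S).
\]

Apply Kai's theorem with an approximation so close that the classes of
the $\ell_j$ in $K_v^\times/p$ are unchanged for $v\in S$, and that
Lemma~\ref{lem-continuity} applies for $v\in S_0$. We call the
resulting point $t\in U(K)$ a \emph{realization} of the datum, and we
write $\pi_j=\ell_j(\alpha,\beta)$. Since $\pi_i-\pi_j=(s_j-s_i)\beta$,
the element $\beta$ is a unit at $\pi_j$. So $t$ has type $j$ there.

\begin{prop}\label{prop-realization}
Let $t$ be a realization of a local datum.
\begin{enumerate}[label=(\roman*)]
\item The map $c\mapsto c(t)$ is injective on $G_S\otimes\bT$, and the
localization of $\eps(t)\cup c(t)$ at $\pi_j$ is
$-\varphi_j(\rho_j(c))$.
\item The reduction of every element of $H^1_f(K,T_t)$ is $c(t)$ for
some $c\in\cS$.
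\end{enumerate}
\end{prop}

\begin{proof}
Evaluation at $(\alpha,\beta)$ identifies $\widetilde G_S$ with the
group of classes in $K^\times/p$ unramified outside $S$ and the
$\pi_j$. For an $S$-unit $x$, Hilbert reciprocity gives
$(\pi_j,x)_{\pi_j}=-\varphi_j(x)$. Together with
Lemma~\ref{lem-local}(iii), this proves (i).

Outside $S$ and the $\pi_j$, the module $T_t$ is unramified and its
local $H^1$ is torsion, so every class is unramified. The reduction of
a Selmer class is therefore the value of some
$c\in\widetilde G_S\otimes\bT$. Let $m_j$ be its coefficient of
$\ell_j$. By reciprocity against $q$, every $S$-unit of valuation $0$
at $v_0$ is a $p$-th power at $v_0$. In $K_{v_0}^\times/p$, the class
of $\ell_0$ is thus that of $qu$, and the class of each other $\ell_j$
is that of $u$. So, at $v_0$,
\[
\eps(t)=q\otimes N_0,\qquad
c(\alpha,\beta)=q\otimes x+u\otimes\sum_jm_j
\]
for some $x\in\bT$. The product of these classes is zero and $N_0$ is
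invertible. Hence $\sum_jm_j=0$, that is, $c\in G_S\otimes\bT$. The
conditions defining $\cS$ now follow from (i) and
Lemmas~\ref{lem-continuity} and~\ref{lem-local}(i).
\end{proof}

\subsection{Shrinking the formal Selmer group}

\begin{prop}\label{prop-shrink}
There is a local datum such that $\rho_j(c)=0$ for all $c\in\cS$ and
all $1\leq j\leq k$.
\end{prop}

\begin{proof}
Choose a datum with $\dim\cS$ minimal. Suppose that $c_0\in\cS$ has
$\rho_j(c_0)\neq0$ for some $j\geq1$. Since $\im N_j$ is a line, we may
write $\rho_j(c_0)=d\otimes\nu$, with $d\in\OO_{K,S}^\times/p$ and
$\nu\in\im N_j$ both nonzero. We have
\[
\varphi_j(d)=0,\qquad \varphi_j(q)=(u,q)_{v_0}\neq0,
\]
so $d$ and $q$ are independent in $K^\times/p$. By Chebotarev's
theorem, there is a place $v_1\notin S$ at which $q$ is a $p$-th power
and $d$ is not. Let $q_1$ generate the corresponding ideal of
$\OO_{K,S_0}$. Adjoin $v_1$ to $S$, with
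$(\alpha_{v_1},\beta_{v_1})=(s_j+q_1,1)$. This gives a new datum, with
functionals $\varphi_i'$ and formal Selmer group $\cS'$. On $S$-units,
\begin{equation}\label{eq-phi}
\varphi_i'=\varphi_i\quad(i\neq j),\qquad
\varphi_j'=\varphi_j+(q_1,\cdot)_{v_1}.
\end{equation}

Let $c'\in\cS'$, and write $c'=c+q_1\otimes x$ with
$c\in G_S\otimes\bT$. Choose a realization $t$ of the new datum. The
valuations of $c'(t)$ at $\pi_j$ and $v_1$ are $m_j(c)$ and $m_j(c)+x$.
Write them as $N_j\xi$ and $N_j\xi_1$, with $\xi,\xi_1\in\im N_j$.

We evaluate the reciprocity relation
$\sum_v\langle c_0(t),c'(t)\rangle_v=0$. At $v\in S$, and at $\pi_i$
for $i\neq j$, both classes lie in a common isotropic subspace. Outside
$S$, $v_1$ and the $\pi_i$, both are unramified. Only $v_1$ and $\pi_j$
remain. Put $\theta=(q_1,d)_{v_1}\neq0$. By
Lemma~\ref{lem-local}(iii), Proposition~\ref{prop-realization}(i) and
\eqref{eq-phi}, the class $\eps(t)\cup c_0(t)$ equals $\theta\nu$ at
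$v_1$ and $-\theta\nu$ at $\pi_j$. Lemma~\ref{lem-local}(ii) therefore
gives
\[
\theta\,\langle\nu,\xi-\xi_1\rangle=0.
\]
The pairing is nondegenerate on the line $\im N_j$, so $\xi=\xi_1$ and
$x=0$.

Thus $c'=c$. The condition at $v_1$ says that
$(q_1,\rho_j(c))_{v_1}=0$, and then \eqref{eq-phi} shows that
$c\in\cS$. Hence $\cS'\subseteq\cS$. But $c_0$ fails the condition at
$v_1$, which contradicts minimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-descent}]
Let $t$ realize the datum of Proposition~\ref{prop-shrink}. Part (iii)
holds because $t$ has type $j$ at $\pi_j$.

For (i), let $n=\operatorname{rk}T$, and let $\cS_t\subseteq\cS$
correspond to the reduction of $H^1_f(K,T_t)$. This finitely generated
module is saturated in $H^1(K,T_t)$. Its $\lambda$-torsion is
isomorphic to $\bT$, since $H^0(K,T_t)=0$. Hence,
\begin{equation}\label{eq-dimension}
\dim\cS_t=\dim_EH^1_f(K,V_t)+n.
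\end{equation}
Restriction to $U_{\overline K}$ sends $c\in\cS_t$ to
$(m_j(c))_{j\geq1}\in H_{\mathrm{par}}/\lambda$. This map is injective.
Indeed, an element of its kernel is a constant class. By
\eqref{eq-residue} it is killed by $N_1,\dots,N_k$, and hence by $N_0$.

For $c\in\cS_t$, the class $\eps\cup c$ has no residues on the affine
line $\PP^1\setminus\{s_0\}$, so it comes from $H^2(K,\bT)$. It
vanishes at $t$ because $c(t)$ lifts to $T_t$. Thus $\eps\cup c=0$, and
$c$ lifts to $H^1(U,T/\lambda^2)$. In particular, its image in
$H/\lambda$ has a $G_K$-invariant lift to $H/\lambda^2$. Since $G_K$
acts trivially on $\lambda H/\lambda^2H$, every lift is invariant.
Choosing a lift $\tilde c\in H_{\mathrm{par}}$, we obtain
\[
(\sigma-1)\tilde c\in\lambda^2H\cap H_{\mathrm{par}}
=\lambda^2H_{\mathrm{par}}\qquad(\sigma\in G_K).
\]
So the image of $\cS_t$ in $\overline{W(T)}$ has dimension at most
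$d(T)$. Lemma~\ref{lem-parabolic}(i) gives $\dim\cS_t\leq d(T)+n$, and
(i) follows from \eqref{eq-dimension}.

For (ii), suppose that $\tilde c\in H^1(U,T)$ specializes to a torsion
class. By (iii) for $j=0$, we have $H^0(K,V_t/T_t)=\lambda^{-1}T/T$.
The torsion classes of $H^1(K,T_t)$ are therefore the cocycles
$\sigma\mapsto(\sigma-1)x/\lambda$ with $x\in T$, and these extend to
torsion classes on $U$. After subtracting one, we may assume that
$\tilde c$ specializes to zero. Its reduction $c$ is the sum of an
element of $G_S\otimes\bT$ and a constant class. Since $\rho_0(c)=0$
and $N_0$ is invertible, \eqref{eq-residue} shows that the constant
class lies in $\OO_{K,S}^\times/p\otimes\bT$. So $c=0$ by
Proposition~\ref{prop-realization}(i). Thus $\tilde c$ is $\lambda$
times another class with torsion specialization. Repeating the
argument, we see that its image in $H/\text{torsion}$ is divisible by
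every power of $\lambda$, and is therefore zero.
\end{proof}

\section{Convolution}\label{sec-conv}

We now construct admissible lattices by additive convolution, in the
sense of Katz \cite{Katz}. The local monodromy calculations are
standard; see also \cite{DM,DW}. We include them because we need their
reductions modulo $\lambda$.

\subsection{Cutting along a circle}\label{subsec-cut}

Consider a nonresonant lattice on a punctured line, and a disk $D$
whose boundary monodromy does not have eigenvalue $1$. The boundary has
no cohomology with coefficients in $V$. By Mayer--Vietoris, $H^1(V)$ is
then the direct sum of the cohomology inside $D$ and the cohomology
outside $D$, and the same holds for parabolic cohomology.

Choose the loops so that those around punctures in $D$ are consecutive,
with product $\partial D$. The \emph{inner summand} is represented by
the cocycles that vanish on $\partial D$ and on the loops around
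punctures outside $D$. The \emph{outer summand} is represented by the
cocycles that vanish on the loops around punctures in $D$. The
coordinates in \eqref{eq-Wbar} do not depend on the choice of loops,
because cocycles with values in $\bT$ are homomorphisms.

\subsection{Admissibility and irreducibility}

Let $T$ be admissible. Write $\zeta^{e_j}$ for the nontrivial
eigenvalue of $\gamma_j$, and $\zeta^e$, with
$e\in\mathcal E\subseteq\F_p^\times$, for the eigenvalues of
$\gamma_\infty$. Let $\nu_j$ generate $\im N_j$. We call $T$
\emph{connected} if $k\geq2$ and any two indices are joined by a chain
of overlapping minimal dependent subsets of the family $(\nu_j)$.

\begin{lem}\label{lem-irreducible}
If $T$ is connected, then $N_1,\dots,N_k$ act absolutely irreducibly on
$\bT$.
\end{lem}

\begin{proof}
Since $N_0$ is invertible, the $\nu_j$ span $\bT$ and the $N_j$ have no
common kernel. Let $A\subseteq\bT\otimes\overline\F_p$ be a nonzero
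stable subspace, and put $J=\{j:\nu_j\in A\}$. For $i\notin J$ we have
$N_iA=0$, so $J$ is nonempty. If $j\in J$ and $i\notin J$, then
$N_iN_j=0$, and taking adjoints gives $N_jN_i=0$. A vector in both the
span of $(\nu_j)_{j\in J}$ and the span of $(\nu_i)_{i\notin J}$ is
therefore killed by all the operators, and is zero. So no minimal
dependent set meets both $J$ and its complement. By connectedness, $J$
contains every index, and $A$ is the whole space.
\end{proof}

\begin{prop}\label{prop-conv}
Let $T$ be admissible and connected, of weight $h$. Let $g\in K(x)$ be
a nonzero constant multiple of $\prod_i(x-b_i')^{e_i'}$, with at least
two factors and with $b_i'\in K$. Put $e'=\sum_ie_i'$. Assume that the
sums $b_j+b_i'$ are distinct, and that
\[
e_i',\qquad e',\qquad e_j+e_i',\qquad e+e'\quad(e\in\mathcal E)
\]
are all nonzero modulo $p$. Then the modules
\[
(T*g)_t=W\bigl(T\otimes\Kum(g(t-x))\bigr)
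\]
form a connected admissible lattice of weight $h+1$ on
$\A^1\setminus\{b_j+b_i'\}$. Its exponent at $b_j+b_i'$ is $e_j+e_i'$,
and its exponents at infinity lie in
$\mathcal E\cup\{e'\}\cup(\mathcal E+e')$. Moreover, writing $\iota$
for the inclusions into $\A^1$, we have
\begin{equation}\label{eq-sum}
R\operatorname{sum}_!\bigl(\iota_*V\boxtimes\iota_!\Kum(g)\bigr)
=\iota_*\bigl((T*g)\otimes E\bigr)[-1].
\end{equation}
\end{prop}

\begin{proof}
For $t\neq b_j+b_i'$, the lattice $T\otimes\Kum(g(t-x))$ on the
$x$-line is nonresonant, with punctures $b_j$ and $t-b_i'$. So $T*g$ is
a lattice of weight $h+1$ by Lemma~\ref{lem-parabolic}.

Let $\tau=t-b_j-b_i'$ be small, and cut along a small fixed disk around
the two colliding punctures. Monodromy in $\tau$ is trivial on the
outer summand. Inside the disk, $V$ is the sum of a constant system and
a Kummer system of exponent $e_j$. The constant system contributes no
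parabolic cohomology. The Kummer system contributes a line, and the
substitution $x=b_j+\tau x'$ shows that monodromy acts on this line by
$\zeta^{e_j+e_i'}$.

For $t$ large, cut along a fixed disk containing the $b_j$ and a disk
of fixed radius containing the $t-b_i'$. On the first disk,
$\Kum(g(t-x))$ is $\Kum(t^{e'})$, so monodromy in $t$ is $\zeta^{e'}$.
On the second, $V$ is constant in $x$ with fiber $V_t$, so the
eigenvalues are the $\zeta^e$. On the remaining region, $V$ is an
iterated extension of the systems $\Kum(x^e)$, and the substitution
$x=tx'$ gives the eigenvalues $\zeta^{e+e'}$. Thus $T*g$ is admissible
with the stated exponents.

The stalk at $t$ of the left side of \eqref{eq-sum} is the compactly
supported cohomology of a middle extension on $\A^1$ without invariants
at infinity. It is concentrated in degree $1$. For $t\neq b_j+b_i'$ it
equals $(T*g)_t\otimes E$. At $t=b_j+b_i'$, it maps isomorphically onto
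the outer summand of a nearby stalk, which is the space of monodromy
invariants. This proves \eqref{eq-sum}.

It remains to check connectedness. Let $\gamma,\gamma'$ be the loops
around the colliding punctures $b_j$ and $t-b_i'$, and let
$\tilde\nu_j\in T_j$ lift $\nu_j$. The inner line contains the cocycle
with values $\tilde\nu_j$ at $\gamma$, $-\gamma^{-1}\tilde\nu_j$ at
$\gamma'$, and $0$ at the other loops. In the coordinates
\eqref{eq-Wbar}, its reduction $\nu_{ji}$ has entry $\nu_j$ at $b_j$
and $-\nu_j$ at $t-b_i'$. Hence $\sum a_{ji}\nu_{ji}=0$ if and only if
\[
\sum_ia_{ji}=0\quad\text{for all }j,\qquad
\sum_ja_{ji}\nu_j=0\quad\text{for all }i.
\]
If $J$ indexes a minimal dependent set for $T$ and $i\neq i'$, it
follows that $J\times\{i,i'\}$ indexes a minimal dependent set for
$T*g$. These sets connect all the indices.
\end{proof}

\section{Rank \texorpdfstring{$r$}{r}}\label{sec-threefolds}

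Let $r$, $p$ and $K$ be as in Theorem~\ref{thm-main}. Choose a positive
multiple $a$ of $r$ with $a\not\equiv0,-r,-2r\pmod p$. Since
$p\geq11$, there is a positive integer $b$ such that none of
\begin{equation}\label{eq-exponents}
\begin{gathered}
b,\quad b+a,\quad b+1,\quad b+2a+2r,\quad b+a-1,\quad b+a+2r+1,\\
2b+a,\quad 2b+a+2r,\quad 2b+2a+2r
\end{gathered}
\end{equation}
is divisible by $p$.

\subsection{The invariants of the first curve}

For $z\in K^\times\setminus\mu_r$, set
\[
f_1(x)=x^a(x^r-1)(x^r-z^r),\qquad W_1=W(\Kum(f_1)).
\]
By \eqref{eq-Wbar}, $\overline W_1$ is the space of vectors with sum
zero indexed by $\{0\}\cup\mu_r\cup z\mu_r$. Dropping the coordinate at
$0$, we write its elements as pairs $(m,m')\in\F_p^r\oplus\F_p^r$. The
rotations $x\mapsto\omega x$, for $\omega\in\mu_r$, preserve $f_1$.
They act on $\overline W_1$ by two copies of the regular
representation, so they give $r$ linearly independent endomorphisms of
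$W_1$.

\begin{lem}\label{lem-count}
The parameter $z$ can be chosen with the following property. Let $M$ be
any $G_K$-stable $\OO$-lattice in $\End(W_1)\otimes E$ such that $G_K$
acts trivially on $M/\lambda$. Then the subspace of $M/\lambda$ killed
by all $\eps(\sigma)$ has dimension at most $r$.
\end{lem}

\begin{proof}
The modules $W_1/\lambda^2$ form a finite local system on the punctured
$z$-line. By Hilbert's irreducibility theorem, we may choose $z$ so
that the image of $G_K$ contains the geometric monodromy group. Let
$\mathfrak g\subseteq\End(\overline W_1\otimes\overline\F_p)$ be the
Lie algebra generated by the $\eps(\sigma)$.

Both $M$ and $\End(W_1)$ are stable under the $\OO$-algebra generated
by the operators $(\sigma-1)/\lambda$. Their reductions therefore have
the same composition factors over this algebra. On
$\End(\overline W_1)$, these operators act by
$\operatorname{ad}\eps(\sigma)$. It is thus enough to show that
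$\End(\overline W_1\otimes\overline\F_p)$ has at most $r$ trivial
composition factors as a $\mathfrak g$-module.

Suppose that a set $C$ of punctures, with exponents $e_i$, contracts
linearly to a point, and that $e_C=\sum_{i\in C}e_i$ is nonzero modulo
$p$. As in Proposition~\ref{prop-conv}, monodromy is $\zeta^{e_C}$ on
the inner summand and $1$ on the outer summand. By
Subsection~\ref{subsec-cut}, these summands reduce to the vectors in
\eqref{eq-Wbar} supported on $C$, and to those whose restriction to $C$
is proportional to $(e_i)$. So $\eps$ of this monodromy sends $(m_i)$
to the vector with entries $e_Cm_i-e_i\sum_{l\in C}m_l$ on $C$ and $0$
elsewhere. Simultaneous contractions contribute additively.

Let $\tau$ be the cyclic shift on $\F_p^r$. The loops around the points
of $\mu_r$ and around $z=0$ show that $\mathfrak g$ contains
\begin{align*}
A_l(m,m')&=(m-\tau^lm',\ m'-\tau^{-l}m')\qquad(l\in\Z/r\Z),\\
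A'(m,m')&=\Bigl(0,\ (a+r)m'+\Bigl(\sum_im_i\Bigr)(1,\dots,1)\Bigr).
\end{align*}
Over $\overline\F_p$, decompose $\overline W_1$ into the
two-dimensional eigenspaces $M_\eta$ of $\tau$, where $\eta^r=1$. On
$M_\eta$ we have
\[
A_l=\begin{pmatrix}1&-\eta^l\\-\eta^{-l}&1\end{pmatrix},\qquad
A'=\begin{pmatrix}0&0\\0&a+r\end{pmatrix}\ (\eta\neq1),\qquad
A'=\begin{pmatrix}0&0\\r&a+r\end{pmatrix}\ (\eta=1).
\]
Let $P_\eta$ and $Q_\eta$ be the upper and lower elementary matrices on
$M_\eta$, extended by zero. For $\eta\neq1$,
\[
\sum_l\eta^{-l}A_l=-r(P_\eta+Q_{\eta^{-1}}).
\]
The two terms on the right have opposite nonzero eigenvalues under
$\operatorname{ad}A'$. So $\mathfrak g$ contains $P_\eta$ and $Q_\eta$
for every $\eta\neq1$. On $M_1$, the eigenvectors of $A_0$ are
$(1,\pm1)$, and those of $A'$ are $(0,1)$ and $(a+r,-r)$. None is
common to both, since $a\not\equiv0,-2r$. Every proper subalgebra of
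$\mathfrak{sl}_2(\overline\F_p)$ stabilizes a line. Hence, for every
$\eta$, the algebra $\mathfrak g$ maps onto $\mathfrak{gl}(M_\eta)$
modulo scalars.

It follows that $\End(M_\eta)$ has exactly one trivial composition
factor. If $\eta\neq\eta'$ and $\eta\neq1$, then $[P_\eta,Q_\eta]$ acts
invertibly on $\Hom(M_\eta,M_{\eta'})$ and on $\Hom(M_{\eta'},M_\eta)$,
so these have none. The total number is $r$.
\end{proof}

\subsection{The threefolds}

Fix $z$ as in Lemma~\ref{lem-count}, and set
\[
f_2(x)=\frac1{f_1(z'/x)},\qquad f_3(x)=x^b(x-z'')^b,\qquad
f_4(x)=\frac1{f_3(x)}.
\]
The function $f_2$ has exponent $a+2r$ at $0$ and exponent $-1$ at $2r$
further points. The sums of the exponents of $f_1,f_2,f_3$ are $a+2r$,
$a$ and $2b$, respectively. Choose $z'\in K^\times$, and then
$z''\in K^\times$, so that all sums $c_1+c_2+c_3$ are distinct, where
$c_i$ runs over the finite zeros and poles of $f_i$. Each choice has to
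avoid only finitely many values. Let $U$ be the complement of these
sums in $\A^1$.

The lattice $\Kum(f_1)$ is admissible and connected. The conditions on
$a$ and $b$ allow two applications of Proposition~\ref{prop-conv}, and
so
\[
T=\bigl((\Kum(f_1)*f_3)*f_2\bigr)\otimes W(\Kum(f_4))(2)
\]
is a connected admissible lattice of weight $-1$ on $U$. Put
$H_i=W(\Kum(f_i))\otimes E$. Poincar\'e duality and the substitution
$x\mapsto z'/x$ give $H_2(1)\cong H_1^\vee$. Likewise,
$H_4(1)\cong H_3^\vee$, and $H_3$ is a line. By \eqref{eq-sum} and the
K\"unneth formula,
\begin{equation}\label{eq-total}
W(T)\otimes E=H_1\otimes H_2\otimes H_3\otimes H_4(2)\cong\End(H_1).
\end{equation}
Lemma~\ref{lem-count} therefore gives
\begin{equation}\label{eq-d}
d(T)\leq r.
\end{equation}

Let $Y\subset\A^4$ be the open set on which each factor of
\[
F=f_1(x_1)f_2(x_2)f_3(x_3)f_4(y)
\]
is invertible, and let $X^\circ\to Y$ be the cover $w^p=F$. Write $Y_t$
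and $X_t^\circ$ for the fibers of $t=x_1+x_2+x_3$. Thus $X_t^\circ$ is
given by \eqref{eq-threefold}, with $f=f_1$ and $g=f_3$. The
decomposition $\Q_p[\mu_p]=\Q_p\times E$ yields
\begin{equation}\label{eq-decomposition}
H^i(X^\circ_{t,\overline K},\Q_p)=H^i(Y_{t,\overline K},\Q_p)\oplus
H^i(Y_{t,\overline K},\Kum(F)\otimes E).
\end{equation}
We call the second summand the \emph{Kummer part}.

\begin{prop}\label{prop-geometry}
The lattice $T$ satisfies the hypotheses of Theorem~\ref{thm-descent}.
For $t\in U(K)$, the variety $X_t^\circ$ has a smooth projective
compactification $X_t$ whose boundary is geometrically a simple normal
crossing divisor with rational components. For this compactification,
\[
H^3(X_{t,\overline K},\Q_p(2))\cong V_t,\qquad h^{3,0}(X_t)\neq0.
\]
\end{prop}

\begin{proof}
The variety $Y_t$ is the product of a twice-punctured affine line and
the complement of three families of parallel lines in a plane. For
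$t\in U$, no three of these lines meet in the affine plane. Let $B_t$
be the blow-up of $\PP^2$ at the three points at infinity on these
lines. Then $B_t\times\PP^1$ is a normal crossing compactification of
$Y_t$.

The orders of $F$ along the line at infinity and the three exceptional
curves are, up to sign, the sum and the pairwise sums of $a+2r$, $a$
and $2b$. Its order along $y=\infty$ is $2b$. Thus $F$ has order prime
to $p$ along every boundary component. Consequently, the Kummer part of
$H^i_c$ maps isomorphically onto the Kummer part of $H^i$, for
$Y_t$ and for each of its two factors. By \eqref{eq-sum}, the Kummer
part vanishes for $i\neq3$, and its second Tate twist for $i=3$ is
$V_t$.

It follows that $V_t$ is a direct summand of
$H^2(\text{surface})\otimes H^1(\text{curve})(2)$ for a smooth
projective surface and curve. This also holds for $t\in U(K_v)$. The
comparison theorem \cite{Tsu} gives hypothesis (b). The
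monodromy-weight conjecture is known in dimension at most $2$, by
\cite{RZ} for $v\nmid p$ and \cite{Mok} for $v\mid p$, together with
alterations \cite{dJ}. This gives (c). Hypothesis (a) follows by
spreading out the family of compactifications over $U$.

The normalization of $B_t\times\PP^1$ in $X_t^\circ$ is toroidal, and
is totally ramified over each boundary component. Let $X_t$ be a
projective toroidal resolution of it \cite{Kato}. Geometrically, each
boundary component is birational to a torus bundle over a stratum of
$B_t\times\PP^1$. These strata are rational, and hence so are the
components. The kernel of restriction from $H^3$ of $X_t$ to $H^3$ of
$X_t^\circ$ is generated by the $H^1$ of the boundary components, and
the image is the part of weight $3$ \cite{Del}. So the kernel is zero.
The first summand of \eqref{eq-decomposition} has weight $6$ for $i=3$,
because $Y_t$ is a hyperplane complement. The Kummer part comes from
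$H^3_c$, so it lies in the image. This identifies
$H^3(X_{t,\overline K},\Q_p(2))$ with $V_t$.

Finally, write $F$ as a constant times $\prod L^{e_L}$, where $L$ runs
over its linear factors. Let $\{\cdot\}$ denote the fractional part,
and choose $\kappa=(p\pm1)/2$ so that $\{\kappa b/p\}<1/2$. The
coefficient of the rational form
\[
\Omega=w^{-\kappa}\prod_LL^{\lfloor\kappa e_L/p\rfloor}\,
dx_1\wedge dx_2\wedge dy
\]
has absolute value a constant times $\prod|L|^{-\{\kappa e_L/p\}}$.
Let $\delta_i$ be the sum of the $\{\kappa e_L/p\}$ over the factors of
$f_i$. Each of $f_1,f_2$ has $2r$ exponents equal to $\pm1$ and one
more exponent prime to $p$. Hence,
\[
\delta_1,\delta_2\geq\frac{r(p-1)+1}{p}\geq1,\qquad
0<\delta_3<1,\qquad \delta_4=2-\delta_3>1.
\]
The form $\Omega$ is square-integrable along the divisors $L=0$. Along
the remaining boundary divisors, square-integrability amounts to
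\[
\delta_1+\delta_2+\delta_3>2,\qquad
\delta_i+\delta_j>1\quad(1\leq i<j\leq3),\qquad \delta_4>1.
\]
All these inequalities hold, so $\Omega$ is holomorphic on $X_t$.
\end{proof}

\subsection{The cycles}

For $\omega\in\mu_r$, define a surface in $X^\circ$ by
\[
Z_\omega:\qquad x_1x_2=\omega z',\qquad x_3=y,\qquad w=1.
\]
It lies in $X^\circ$ because $f_2(\omega z'/x_1)=1/f_1(x_1)$. The
function $t$ is nonconstant on $Z_\omega$, so its fibers
$Z_{\omega,t}$ have codimension $2$ in $X_t^\circ$.

Over $U$, the Kummer part of the cohomology of the fibers is
concentrated in degree $3$. The Kummer part of the class of $Z_\omega$
in continuous \'etale cohomology \cite{Jan} is therefore an element
\[
\mathfrak z_\omega\in H^1(U,V).
\]
Its specialization at $t$ is the Kummer part of the class of
$Z_{\omega,t}$.

\begin{lem}\label{lem-independent}
The images of the $r$ classes $\mathfrak z_\omega$ in
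$H^1(U_{\overline K},V)$ are linearly independent over $E$.
\end{lem}

\begin{proof}
The Kummer part of $H^4(X^\circ_{\overline K},\Q_p(2))$, with or
without compact supports, is the tensor product in \eqref{eq-total}.
Restricting it to the open set lying over $U$ gives the inclusion
$W(T)\otimes E\subseteq H^1(U_{\overline K},V)$. So it suffices to
prove independence in the tensor product.

The surface $Z_\omega$ lies over the product of the graph of
$x\mapsto\omega z'/x$ and a diagonal. Its class is the tensor product
of the endomorphisms these induce. Under \eqref{eq-total}, they are the
rotation by $\omega^{\pm1}$ on $H_1$ and the identity on $H_3$. We saw
before Lemma~\ref{lem-count} that the rotations are independent.
\end{proof}

\begin{lem}\label{lem-AJ}
For $t\in U(K)$, the image of $\AJ$ on $\CH^2(X_t)_0\otimes\Q_p$ is
contained in $H^1_f(K,V_t)$ and contains the $E$-span of the
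specializations of the $\mathfrak z_\omega$.
\end{lem}

\begin{proof}
At $v\mid p$, Abel--Jacobi classes lie in $H^1_g$ by
\cite[Theorem~B]{NN}. The first assertion follows from
\eqref{eq-purity}.

Let $Z$ be a $\mu_p$-translate of $Z_{\omega,t}$, and let $\overline Z$
be its closure in $X_t$. The affine threefold $X_t^\circ$ has no
geometric $H^4$, so $H^4$ of $X_t$ is generated by the $H^2$ of the
boundary components \cite{Del}. These components are rational surfaces.
Thus $\overline Z$ is homologous to a $\Q$-linear combination of
boundary curves, which we may average over its Galois conjugates.
Subtracting this average gives an element of $\CH^2(X_t)_0\otimes\Q$
whose restriction to $X_t^\circ$ is $Z$. Cycle classes and the
Hochschild--Serre spectral sequence commute with restriction, so its
Abel--Jacobi class is the Kummer part of the class of $Z$. Translation
by $\mu_p$ multiplies this class by the powers of $\zeta$, which span
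$E$ over $\Q_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Proposition~\ref{prop-geometry}, we may apply
Theorem~\ref{thm-descent} to $T$ and any finite set $S_0$. Let $t$ be
the resulting parameter. Part (i) of that theorem and \eqref{eq-d} give
\[
\dim_EH^1_f(K,V_t)\leq r.
\]
By part (ii) and Lemma~\ref{lem-independent}, the $r$ classes
$\mathfrak z_\omega$ remain independent at $t$. Lemma~\ref{lem-AJ} then
shows that $H^1_f(K,V_t)$ has dimension exactly $r$ and equals the
image of $\AJ$.

By part (iii) and Lemma~\ref{lem-irreducible}, the operators
$(\sigma-1)/\lambda$ act absolutely irreducibly on $T_t/\lambda$. Hence
$V_t$ is absolutely irreducible over $E$. Together with
Proposition~\ref{prop-geometry}, this proves assertions (i) and (ii).

For (iii), let $V'\subseteq V_t$ be the $E$-span of the images of the
rational Tate modules of Jacobians under all correspondences defined
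over $\overline K$. It is $G_K$-stable, and its Hodge--Tate weights are
among those of a Tate module. Since $h^{3,0}(X_t)\neq0$, we have
$V'\neq V_t$, and so $V'=0$. Over a finite extension $K'/K$, the class
of an algebraically trivial cycle comes from $H^1(K',V')$ and therefore
vanishes. Restriction to $K'$ is injective on $H^1(K,V_t)$, which
proves (iii).

Finally, $V_t$ is ramified at a place outside $S_0$. Given finitely
many of these threefolds, repeat the construction with $S_0$ containing
every place at which one of their representations ramifies. The new
representation is isomorphic to none of the earlier ones, so there are
infinitely many.
\end{proof}

\end{document}
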